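# Separating jumps from volatility in high-frequency data: the minimax limits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately the volatility and the jumps of a discretely observed Itô semimartingale can be separated. On the Jacod–Reiß class with jump activity $r\in[1,2)$ and bound $A$, the minimax risk for integrated volatility is asymptotic to $\frac A2\big((2-r)A\log n/n\big)^{1-r/2}$. The rate was previously known only up to a factor $n^{\epsilon}$. For $H$-Hölder volatility, the logarithm persists exactly when $H<1-r/2$, and we again find the constant. For $\beta$-stable jumps of unknown scale, the rate $n^{-1/2}$ is attainable if and only if $\beta\le(4+8H)/(3+2H)$. For the Lévy density, we find the minimax rate under stochastic volatility, including an error floor that no time span removes. The lower bounds use volatility to imitate jumps exactly on the observation grid.

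## 1. Introduction

Let $X$ be a real Itô semimartingale with drift $b_t$, spot variance $c_t$ and jump measure $F_t(dx)$, relative to the truncation $x1_{|x|\le1}$. Each $X$ may live on its own filtered space. We observe $Z_i=X_{i\Delta}-X_{(i-1)\Delta}$ for $i\le n$, and we assume $T=n\Delta\ge1$. Put
$$V=\frac1T\int_0^Tc_t\,dt,\qquad R(\mathcal C)=\inf_{\hat V}\sup_{X\in\mathcal C}E|\hat V-V|,\qquad \ell=\log(1/\Delta).$$
All asymptotics are as $\Delta\to0$, uniformly in $T\ge1$ unless $T=1$ is specified.

### 1.1 Previous results

For Lévy processes, Comte and Genon-Catalot [6] estimate a weighted Lévy density of smoothness $\alpha$ with error $T^{-\alpha/(2\alpha+1)}$, under side conditions such as $n\Delta^2\le1$. They also estimate the volatility at rate $n^{-1/2}$ when the jump activity is below one and $\Delta$ is small enough. They note the absence of lower bounds. Lower bounds of order $T^{-\alpha/(2\alpha+1)}$ are given in [5, 10], but these do not show whether a restriction on $\Delta$ is necessary. The underlying question is how much of the distinction between jumps and volatility survives sampling.

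For volatility, Jacod and Reiß [13] formalized this question using the class
$$\mathcal S^r_A=\Big\{X:\ |b_t|+c_t+\int(|x|^r\wedge1)F_t(dx)\le A\ \text{ for all }t\Big\}.$$
Take $T=1$ and write $\gamma=1-r/2$. For $r<1$ the minimax rate is $n^{-1/2}$. For $r\ge1$ the best known results are as follows.

* Mancini's truncated realized variance [16] attains $n^{-\gamma+\epsilon}$ for every $\epsilon>0$ [13].
* For $r>1$, the minimax rate on the Lévy subclass is $(n\log n)^{-\gamma}$ [13].
* Liu [15, Corollary 3.9] recently raised the lower bound on $\mathcal S^r_A$ to $n^{-\gamma}$, using jumps that react to the price within a sampling interval. This left the rate between $n^{-\gamma}$ and $n^{-\gamma+\epsilon}$.
* For stable-like jumps of any index $\beta<2$, Jacod and Todorov [14] recover $n^{-1/2}$, provided the volatility is itself an Itô semimartingale.

### 1.2 New results

Throughout, $r\in[1,2)$ and $\gamma=1-r/2$.

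**Theorem 1 (the Jacod–Reiß class).** For every $A>0$,
$$R(\mathcal S_A^r)\sim\frac A2\,\big(2\gamma A\,\Delta\ell\big)^{\gamma}.$$
For fixed $\Lambda>2\gamma A$ and $v=(\Lambda\Delta\ell)^{1/2}$, the estimator
$$\hat V=\frac1T\sum_{i=1}^nZ_i^21_{|Z_i|\le v}-\frac A2v^{2\gamma}$$
has maximal risk at most $(1+o(1))\frac A2v^{2\gamma}$.

For $T=1$ the rate is therefore $(\log n/n)^{1-r/2}$. The logarithm, which is a gain for Lévy processes, becomes a loss. The rate $n^{-1/2}$ already fails at $r=1$, where the jumps have finite variation. Truncated realized variance is rate optimal, and after recentring it attains the constant as $\Lambda\downarrow2\gamma A$. A threshold of the same form was shown in [11] to be best among truncated estimators for a Brownian motion plus a stable process.

Next we impose regularity on the volatility. Fix positive constants $A,B,L,\bar c$. For $H\in[0,1]$, let $\mathcal X_H$ be the class defined by
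$$|b_t|\le B,\qquad 0\le c_t\le\bar c,\qquad |c_t-c_s|\le L|t-s|^H .$$
If $H=0$ and $L\ge\bar c$, the last condition is void. Let $\mathcal A^r_H$ consist of the $X\in\mathcal X_H$ with $\int(|x|^r\wedge1)F_t(dx)\le A$.

**Theorem 2 (rough volatility).**

(a) If $0\le H<\gamma$, then $R(\mathcal A_H^r)\sim\frac A2\big(2(\gamma-H)\,\bar c\,\Delta\ell\big)^\gamma$.

(b) If $\gamma\le H\le1$, then $R(\mathcal A^r_H)\asymp\Delta^\gamma$.

(c) If $H<\gamma$ and $T=1$, the order $(\Delta\ell)^\gamma$ is already forced by two members of $\mathcal A_H^r$: a Lévy process and a continuous martingale.

The lower bound in (b) is essentially Liu's, and we include a short proof. By (c), regularity of $F_t$ in time cannot remove the logarithmic loss in (a).

When the jumps have a known form, roughness costs a power of $n$. For $\beta\in(1,2)$, let $\mathcal B_H^\beta$ consist of the $X\in\mathcal X_H$ with $F_t(dx)=\theta|x|^{-1-\beta}dx$, where $\theta\in[0,A]$ is an unknown constant.

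**Theorem 3 (stable jumps).** For $T=1$ and all $H\in[0,1]$,
$$R(\mathcal B^\beta_H)\asymp n^{-1/2}+n^{-(1+H)\frac{4-\beta}{4+\beta}} .$$
In particular, $n^{-1/2}$ is attainable if and only if $\beta\le\frac{4+8H}{3+2H}$.

Thus the Jacod–Todorov rate does not extend, for all $\beta$, to any Hölder class with $H<1/2$. This holds even when the jump law is known up to one number. The critical index is $4/3$ at $H=0$. It is $3/2$ at the value $H=0.1$ reported in [12], which lies within the range of activity estimates in [1].

Finally, fix $x_0>0$ and $\alpha>0$. Let $\mathcal D^\alpha$ consist of the $X\in\mathcal X_0$ for which $F_t=\nu$ is deterministic and constant, $\int(x^2\wedge1)\,d\nu\le A$, and $\nu$ has a density $\nu(x)$ on $I=[x_0/2,3x_0/2]$ with Hölder norm of order $\alpha$ at most $A$.

**Theorem 4 (the Lévy density).**
$$\inf_{\hat\nu}\sup_{X\in\mathcal D^\alpha}E|\hat\nu-\nu(x_0)|\asymp T^{-\frac{\alpha}{2\alpha+1}}+\Delta^{\frac\alpha{\alpha+2}} .$$

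The continuous-record rate is therefore attainable if and only if $n\Delta^{3(\alpha+1)/(\alpha+2)}=O(1)$. At $\alpha=1$ this reads $n\Delta^2=O(1)$. Side conditions of the kind used in [6] are thus necessary once volatility is stochastic.

These are minimax statements over classes, and the least favourable models depend on the sampling grid. Constants are identified only in Theorems 1 and 2(a).

**Notation.** We write $\varphi_t$ for the $N(0,t)$ density, $W$ for a Brownian motion, and $N$ for an independent standard normal variable. Constants $C$ and $O(\cdot)$ may depend on fixed parameters, including an auxiliary $\delta\in(0,1)$. They do not depend on $n$, $\Delta$ or $X$.

## 2. Imitating jumps by volatility

### 2.1 Cells

A *cell* is a process $Y$ on $[0,1]$ with $Y_0=0$. Given $\sigma>0$, we build $X$ by concatenating independent copies of $Y$, scaled by $\Delta$ in time and by $\sigma\sqrt\Delta$ in space. If $Y$ has spot variance $c$ and jump measure $G$, then $X$ has spot variance $\sigma^2c$, and
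$$\int|x|^rF(dx)=\sigma^r\Delta^{-\gamma}\int|x|^rG(dx).\tag{1}$$

For such an $X$, the variable $V$ is an average of $n$ bounded i.i.d. variables. Suppose two such processes lie in $\mathcal C$, and let $\mathrm{TV}$ be the total variation distance between their observation laws. The two-point argument gives
$$R(\mathcal C)\ge\tfrac12(1-\mathrm{TV})\,|E^0V-E^1V|-Cn^{-1/2}.\tag{2}$$
The last term is absent if $V$ is deterministic in both models. If the two cells have the same terminal law, then $\mathrm{TV}=0$.

### 2.2 The imitation lemma

We use the following superposition principle ([9, Theorem 2.6], [17, Theorem 2.5]).

> Let $a\ge0$ be a bounded Borel function on $[0,1]\times\mathbb R$. Let $(p_s)$ be a weakly continuous family of probability measures solving $\partial_sp_s=\frac12\partial_x^2(a(s,\cdot)p_s)$ in the sense of distributions. Then there is a continuous process $\xi$ with $\xi_s\sim p_s$ such that, in the filtration of $\xi$, the process $\xi_s-\xi_0$ is a martingale with quadratic variation $\int_0^sa(u,\xi_u)\,du$.

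Reading a local variance off a path of laws is Dupire's idea [8]. For its use in Skorokhod embedding see [7], and for embeddings in bounded time see [4]. The next lemma converts such an embedding into a small, smooth change of volatility.

**Lemma 5.** Fix $t_0\in(0,1)$ and a smooth probability density $\psi$ with compact support in $(\frac{1+t_0}2,1)$. Let $(\pi_s)_{0\le s\le1}$ be a weakly continuous family of probability densities such that
$$\partial_s\pi_s=\tfrac12\partial_x^2k_s,\qquad |k_s|\le w\,\pi_s,\qquad 0<w\le\min\{(1-t_0)/4,\ 1/\|\psi\|_\infty\}.$$
Then any process with $Y_{t_0}\sim\pi_0$ can be continued on $[t_0,1]$ by continuous martingale increments so that $Y_1\sim\pi_1*\varphi_{1-t_0}$. The spot variance of the continuation is
$$c_t=1+\zeta\psi(t),\qquad|\zeta|\le w,\qquad E\zeta=\int_0^1\!\!\int k_s(x)\,dx\,ds .$$

In other words, the process starts from $\pi_0$ but ends exactly as a Brownian motion started from $\pi_1$ would.

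*Proof.* The densities $p_s=\varphi_{ws}*\pi_s$ solve the equation in the superposition principle with
$$a(s,\cdot)=w+\frac{\varphi_{ws}*k_s}{p_s}\in[0,2w].$$
Let $\xi$ be the resulting process, and let $\tau\le2w$ be its total quadratic variation. Then $E\tau=w+\iint k_s$.

By the Dambis–Dubins–Schwarz theorem, on an extension of the space, $\xi_1=\xi_0+W_\tau$. Here $W$ is a Brownian motion and $\tau$ is a stopping time, in a filtration in which $\xi_0$ is known at time zero. Set $\zeta=\tau-w$ and
$$Y_{t_0+t}=\xi_0+\int_0^t\sqrt{1+\zeta\psi(t_0+u)}\,dW_u .$$
The integrand is adapted, because $\tau$ occurs before $\psi(t_0+\cdot)$ becomes nonzero. Also $Y_{t_0+\tau}=\xi_1$.

Given the past at $\tau$, the increment $Y_1-\xi_1$ is centred Gaussian with variance
$$1-t_0-\tau+\zeta=1-t_0-w.$$
This variance is deterministic, and $\xi_1\sim\pi_1*\varphi_w$. Hence $Y_1\sim\pi_1*\varphi_{1-t_0}$. To append the construction to a given process, use its conditional law given $\xi_0=Y_{t_0}$. ∎

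Suppose the spot variance of a cell has the form $1+\zeta\psi$ on all of $[0,1]$, with $|\zeta|\le w$. After concatenation,
$$|c_t-c_s|\le Cw\min(1,|t-s|/\Delta)\le Cw\Delta^{-H}|t-s|^H.$$
The volatility constraints of $\mathcal X_H$ therefore hold whenever
$$\sigma^2<\bar c\ \text{ is fixed and }\ w\Delta^{-H}\text{ is small enough}.\tag{3}$$

We need two applications of Lemma 5. The first hides jumps in the Gaussian tail.

**Lemma 6.** Let $\pi_0,\pi_1$ be symmetric probability densities with $|\pi_j/\varphi_{t_0}-1|\le\eta$. If $\eta$ is small enough, the conclusion of Lemma 5 holds with $w=8\eta$ and $E\zeta=\int x^2(\pi_1-\pi_0)$.

*Proof.* Take $\pi_s=(1-s)\pi_0+s\pi_1$ and
$$k(x)=2\int_0^\infty z\,(\pi_1-\pi_0)(|x|+z)\,dz.$$
By symmetry $k'(0)=0$, so $k''=2(\pi_1-\pi_0)$. Since $\varphi_{t_0}(|x|+z)\le\varphi_{t_0}(x)e^{-z^2/2}$, we get $|k|\le4\eta\varphi_{t_0}\le8\eta\pi_s$. Fubini's theorem gives $\int k=\int x^2(\pi_1-\pi_0)$. ∎

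The second application hides a change of Lévy density by altering the volatility just after jumps.

**Lemma 7.** Fix $\beta\in(1,2)$, $\theta>0$ and $\sigma^2=\bar c/2$, and put $\nu_0(x)=\theta|x|^{-1-\beta}$. There is $\eta_0>0$ with the following property. Let $d$ be a compactly supported function with $|d|\le\nu_0/4$, and define
$$\kappa(x)=2\int_x^\infty(y-x)d(y)\,dy\quad(x>0),\qquad \kappa(x)=2\int_{-\infty}^x(x-y)d(y)\,dy\quad(x<0).$$
Suppose that
$$|\kappa(x)|\le\eta_0\,\Delta^H(x^2\wedge\Delta)\,\nu_0(x).\tag{4}$$
Then there is an $X\in\mathcal X_H$, built from cells, with $F_t=\nu_0$ and $EV=\sigma^2+\int x^2d(x)\,dx$. Its observations have the same law as those of the centred Lévy process with Gaussian variance $\sigma^2$ and Lévy density $\nu_0+d$.

*Proof.* Put $\varepsilon=\Delta^{1-\beta/2}$. In cell units, $\nu_0$ becomes $G_0(x)=\theta\sigma^{-\beta}\varepsilon|x|^{-1-\beta}$, and $d$ becomes a function $D$ with $|D|\le G_0/4$. Define $\tilde\kappa$ from $D$ as $\kappa$ was defined from $d$. Condition (4) gives
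$$|\tilde\kappa(x)|\le C\eta_0\Delta^H\varepsilon\,(x^2\wedge1)|x|^{-1-\beta}.\tag{5}$$
Taylor's formula gives
$$\int(e^{iux}-1-iux)D(x)\,dx=-\frac{u^2}2\int e^{iux}\tilde\kappa(x)\,dx.$$
Let $\pi_s$ be the centred infinitely divisible density with Gaussian variance $1/2$ and Lévy density $G_0/2+sD$. The last identity shows that $\partial_s\pi_s=\frac12\partial_x^2(\tilde\kappa*\pi_s)$.

With $\omega(x)=(1+|x|)^{-1-\beta}$, we claim that
$$\varepsilon\,\omega/C\le\pi_s\le C\omega.\tag{6}$$
Let $g=(G_0/2+sD)1_{|x|>1}$, which is comparable to $\varepsilon\omega$ on $|x|>1$. Then
$$\pi_s=e^{-\int g}\sum_{j\ge0}\frac{p*g^{*j}}{j!},$$
where $p$ is the density of $N(0,1/2)$ plus an independent variable with uniformly bounded exponential moments. Hence $p\le Ce^{-|x|}$, and $p\ge1/C$ on $[-2,2]$. The inequality $\omega*\omega\le C\omega$ gives the upper bound in (6). The terms $j=0$ and $j=1$ give the lower bound.

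By (5) and (6),
$$|\tilde\kappa*\pi_s|\le C\eta_0\Delta^H\varepsilon\omega\le C\eta_0\Delta^H\pi_s.$$
So Lemma 5 applies with $t_0=1/2$, and (3) holds if $\eta_0$ is small.

On $[0,1/2]$, let $Y$ be the Lévy process with triplet $(0,1,G_0)$, so that $Y_{1/2}\sim\pi_0$. On $[1/2,1]$, use the continuation from Lemma 5 and add an independent symmetric stable process with Lévy density $G_0$. Then $Y_1$ is centred and infinitely divisible, with Gaussian variance $1$ and Lévy density $G_0+D$. Finally, $E\zeta=\int\tilde\kappa=\sigma^{-2}\int x^2d(x)\,dx$. ∎

## 3. Lower bounds

In §§3.1–3.4 put $\varepsilon=\Delta^\gamma$. Since $T\ge1$ and $\gamma\le1/2$,
$$n^{-1/2}\le\varepsilon=o\big((\Delta\ell)^\gamma\big).\tag{7}$$
A *clock* with a given sub-probability density is an independent random time with that density, equal to $\infty$ with the remaining probability. If its density on $[0,1]$ is at most $\lambda<1$, its hazard rate is at most $\lambda/(1-\lambda)$.

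### 3.1 Theorem 1

Fix $\delta$ and set
$$t_0=1-\delta,\quad\sigma^2=(1-\delta)A,\quad K=\sqrt{2t_0\gamma\ell},\quad\lambda=(1-\delta)A\varepsilon(\sigma K)^{-r}.$$
Let $u_K$ be the uniform density on $\{K-1\le|x|\le K\}$. Define a cell $Y^1$ by an initial coin toss.

* With probability $\delta$, it is a Brownian motion.
* Otherwise it is constant on $[0,t_0]$, except for one jump with law $u_K$ at a clock of density $\lambda$ on $[0,t_0]$. On $[t_0,1]$ it moves as a Brownian motion if it has jumped, and stays at zero if it has not.

The drift is zero, and the cell never has volatility and jump intensity at the same time. By (1), the concatenated process lies in $\mathcal S_A^r$ for small $\Delta$.

The law of $Y^1_1$ has an atom at zero of mass $p=(1-\delta)(1-\lambda t_0)$. The rest is $(1-p)\,\pi_1*\varphi_{1-t_0}$, where
$$(1-p)\pi_1=\delta\varphi_{t_0}+(1-\delta)\lambda t_0u_K .$$
Consequently
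$$|\pi_1/\varphi_{t_0}-1|\le C\lambda e^{K^2/(2t_0)}\le CK^{-r}\to0.$$

Let $Y^0$ be identically zero with probability $p$. Otherwise let it be a Brownian motion on $[0,t_0]$, continued by Lemma 6 with $\pi_0=\varphi_{t_0}$. After scaling, this is a continuous martingale with spot variance at most $\sigma^2(1+o(1))\le A$.

The two cells are square-integrable martingales with the same terminal law. Their mean integrated variances therefore differ by the expected squared jump of $Y^1$:
$$E^0V-E^1V\sim\sigma^2(1-\delta)\lambda t_0K^2=(1-\delta)^3A\varepsilon(\sigma K)^{2\gamma}.$$
Apply (2) and (7), and then let $\delta\downarrow0$. ∎

### 3.2 Theorem 2(a)

Now the volatility cannot be switched off. A path that jumps into the Gaussian tail may diffuse further out, beyond the range that volatility can imitate. We cancel those paths exactly by adding much rarer jumps to the other model.

Set $t_0=1-\delta$, $\sigma^2=(1-\delta)\bar c$, and
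$$K_0=\sqrt{2t_0(\gamma-H)\ell},\qquad K_1=(1-\delta)K_0,\qquad\lambda=(1-\delta)A\varepsilon(\sigma K_1)^{-r}.$$
For $j=0,1$, let $Y^j$ on $[0,t_0]$ be a Brownian motion with at most one jump, governed by a clock of density $\lambda_j(s)$. If the clock rings while the process is at $y\in(-K_j,K_j)$, the process jumps to $\pm K_j$ with probabilities $\frac12(1\pm y/K_j)$. Otherwise nothing happens.

The jump has mean zero and second moment $K_j^2-y^2$. The time of an actual jump has density
$$m_j(s)=\lambda_j(s)P(|W_s|<K_j).$$
Given that time, the two destinations are equally likely by symmetry.

Take $\lambda_1=\lambda$. Let $\vartheta$ be the exit time from $(-K_0,K_0)$ of a Brownian motion started at $K_1$. Define $\lambda_0$ by
$$m_0(s)=E[m_1(s-\vartheta);\ \vartheta\le s].$$
Since $K_0-K_1\to\infty$, we have $\sup\lambda_0\le2\lambda P(\vartheta\le1)=o(\lambda)$. By (1) and Jensen's inequality, both models satisfy the jump constraint. Their scaled jumps are centred and smaller than one, so their drifts vanish.

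We split the laws at time $t_0$ into three kinds of contribution.

1. Consider the paths of $Y^1$ that jump and then hit $\pm K_0$. Their hitting time has density $m_0$, and the sign is symmetric. By the strong Markov property, they contribute exactly the same measure as the paths of $Y^0$ that jump.
2. The paths of $Y^1$ that jump and do not then hit $\pm K_0$ contribute a symmetric density $q$ supported in $[-K_0,K_0]$. It satisfies $q\le\lambda\int_0^1(2\pi s)^{-1/2}ds\le\lambda$.
3. The paths of $Y^j$ without a jump contribute a symmetric density $q_j$ with $(1-\lambda)\varphi_{t_0}\le q_j\le\varphi_{t_0}$.

It follows that $q_0$ and $q_1+q$ have the same mass. Normalize them to probability densities $\pi_0$ and $\pi_1$. Then
$$|\pi_j/\varphi_{t_0}-1|\le C\lambda e^{K_0^2/(2t_0)}\le CK_1^{-r}\Delta^H=o(\Delta^H).$$

On the event that $Y^0$ has not jumped, continue it by Lemma 6. In all other cases, continue $Y^0$ and $Y^1$ by Brownian motion. The terminal laws agree, and both models lie in $\mathcal A_H^r$ by (3).

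The expected squared jump is $(1+o(1))\lambda t_0K_1^2$ for $Y^1$ and $o(\lambda K_1^2)$ for $Y^0$. Both cells are square-integrable martingales, so
$$E^0V-E^1V\sim\sigma^2\lambda t_0K_1^2=(1-\delta)^2A\varepsilon(\sigma K_1)^{2\gamma}.$$
Apply (2) and (7), and let $\delta\downarrow0$. ∎

### 3.3 Theorem 2(b)

As in [15], we let jumps imitate extra Gaussian variance. Take $\sigma^2=\bar c/2$ and $\lambda=\eta\varepsilon$, with $\eta$ a small constant. For $s\in[1/2,1]$, put
$$g_s=(\varphi_{s+\lambda}-\varphi_s)/\lambda.$$
This function is even, negative on an interval around zero, and positive outside it. Its negative part satisfies $g_s^-\le\varphi_s$.

Let $\rho_s$ have density proportional to $g_s^+$ on $(0,\infty)$. Since $g_s$ is the average of $\frac12\varphi_u''$ over $u\in[s,s+\lambda]$, we have $E\rho_s^2\le C$.

Run a Brownian motion with a clock of density $2\lambda$ on $[1/2,1]$. If the clock rings at time $s$ and position $y$, jump with probability $g_s^-(y)/\varphi_s(y)$. The destination is $\pm\rho_s$, with probabilities $\frac12(1\pm y/\rho_s)$. These are valid because $\rho_s\ge|y|$.

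This step changes the law $\varphi_s$ into $\varphi_s+g_s$. Since $g_s*\varphi_{1-s}=g_1$, the terminal density is $\varphi_1+\lambda g_1=\varphi_{1+\lambda}$.

After scaling, the process has constant spot variance $\sigma^2$, and
$$\int|x|^rF_t(dx)\le C\eta,\qquad |b_t|\le\int x^2F_t(dx)\le C\lambda.$$
It thus lies in $\mathcal A^r_H$. Its observations have the law of those of a Brownian motion with variance $\sigma^2(1+\lambda)$. By (2), $R(\mathcal A_H^r)\ge\sigma^2\lambda/2$. ∎

### 3.4 Theorem 2(c)

Set
$$\sigma^2=\bar c/2,\qquad u=\sqrt{2\ell},\qquad K=(\gamma-H)\ell/(2u),\qquad \lambda=A\varepsilon(\sigma K)^{-r}.$$
Let $Y^1=W+J$, where $J$ is an independent compound Poisson process with rate $\lambda$ and symmetric jumps $\pm K$. The density $q$ of $W_{1/2}+J_1$ satisfies
$$e^{-\lambda}\le\frac{q(x)}{\varphi_{1/2}(x)}=Ee^{2xJ_1-J_1^2}\le\exp\big(\lambda e^{2K|x|}\big).$$
On $[-u,u]$ this ratio is $1+o(\Delta^H)$. Chernoff's bound with parameter $2u$ gives $\int_{|x|>u}q=O(\Delta^2)$.

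Replace $q$ by $\varphi_{1/2}$ outside $[-u,u]$, and normalize to obtain $\pi_1$. Lemma 6, with $t_0=1/2$ and $\pi_0=\varphi_{1/2}$, gives a continuous cell $Y^0$ satisfying (3). The observation laws satisfy $\mathrm{TV}=O(n\Delta^2)\to0$. Bounding the tails by Cauchy–Schwarz gives $E\zeta=\lambda K^2+O(\Delta)\asymp(\Delta\ell)^\gamma$. Now apply (2). ∎

### 3.5 Theorem 3

The Gaussian scale model gives the lower bound $n^{-1/2}$. We may therefore assume $(1+H)\frac{4-\beta}{4+\beta}<\frac12$, which implies $H<\beta/4$. Take $\theta=A/2$ in Lemma 7. With $\eta$ a small constant, put
$$v=\Delta^{\frac{2+2H}{4+\beta}}\ge\sqrt\Delta,\qquad\rho=\eta v^{\beta/2},\qquad d=\rho\,\nu_01_{[-v,v]}.$$
Since $\rho v^2=\eta\Delta^{1+H}$,
$$0\le\kappa(x)\le C\rho\,x^2\nu_0(x)1_{|x|\le v}\le C\eta\Delta^H(x^2\wedge\Delta)\nu_0(x).$$
Thus (4) holds. Let $X^0\in\mathcal B_H^\beta$ be the process given by Lemma 7. Let $X^1\in\mathcal B^\beta_H$ be the Lévy process with triplet $(0,\sigma^2,(1+\rho)\nu_0)$.

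The Lévy densities $\nu_0+d$ and $(1+\rho)\nu_0$ differ only on $|x|>v$. The Kullback–Leibler divergence between the corresponding Poisson processes of jumps is at most $C\rho^2v^{-\beta}=C\eta^2$. Hence $\mathrm{TV}\le1/2$ for small $\eta$. On the other hand,
$$E^0V-E^1V=\int x^2d(x)\,dx\asymp\rho v^{2-\beta}\asymp\Delta^{(1+H)\frac{4-\beta}{4+\beta}}.$$
This dominates $n^{-1/2}$, so (2) gives the result. ∎

### 3.6 Theorem 4

Take $\nu_0(x)=\theta|x|^{-5/2}$ with $\theta$ small. Choose $\Psi\in C_c^\infty(-1,1)$ with $\Psi''(0)=1$. For $h\le x_0/8$, put
$$d(x)=\eta h^\alpha\,\Psi''\big((x-x_0)/h\big).$$
For a small constant $\eta$ we have $|d|\le\nu_0/4$. The centred Lévy processes with Gaussian variance $\bar c/2$ and Lévy densities $\nu_0$ and $\nu_0+d$ then lie in $\mathcal D^\alpha$. Their densities at $x_0$ differ by $\eta h^\alpha$.

Since $\int xd(x)\,dx=0$, these two processes differ only through their jumps in $I$. The Kullback–Leibler divergence of their continuous records is at most $C\eta^2Th^{2\alpha+1}$. Taking $h\asymp T^{-1/(2\alpha+1)}$ gives the first term of the lower bound.

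For the second term take $h=\Delta^{1/(\alpha+2)}$. Then $\kappa(x)=2\eta\Delta\,\Psi((x-x_0)/h)$, which satisfies (4) with $H=0$. Lemma 7 gives a member of $\mathcal D^\alpha$ with Lévy density $\nu_0$ whose observations have *exactly* the same law as those of the Lévy process with density $\nu_0+d$. The risk is therefore at least $\frac\eta2\Delta^{\alpha/(\alpha+2)}$, whatever the value of $T$. ∎

## 4. Upper bounds

On the $i$th sampling interval put
$$Y_t=\frac{X_{(i-1+t)\Delta}-X_{(i-1)\Delta}}{\sqrt\Delta},\quad 0\le t\le1,\qquad Y^{(i)}=Y_1=\frac{Z_i}{\sqrt\Delta}.$$
Write $E_0$ and $P_0$ for conditioning on the past at the left endpoint. In rescaled time, $Y$ has spot variance $c_t$, a jump measure $G_t$, and drift $\sqrt\Delta\,b_t$ relative to truncation at $\Delta^{-1/2}$. Its continuous martingale part $M$ satisfies $E_0e^{uM_t}\le e^{u^2\bar ct/2}$.

### 4.1 Estimates on one interval

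In §§4.1–4.4, $X\in\mathcal A_H^r$ and $\varepsilon=\Delta^\gamma\ge\sqrt\Delta$. Then
$$\int_{|x|\le\Delta^{-1/2}}|x|^rG_t(dx)\le A\varepsilon,\qquad G_t(|x|>\Delta^{-1/2})\le A\Delta .$$
Let $\|\phi\|_{C^2}=\max_{j\le2}\|\phi^{(j)}\|_\infty$. Because $x^2\wedge|x|\le|x|^r$, the drift and jump terms of the generator applied to $\phi$ are bounded by $C\varepsilon\|\phi\|_{C^2}$.

Apply this to the process $Y-M$ with $\phi(y)=1-e^{-y^2}$. It gives $P_0(|Y_t-M_t|>1)\le C\varepsilon$.

Now let $a\in[0,\bar c]$ be known at the left endpoint. For $s\le t\le1$ and $K\ge1$, it follows that
$$P_0\big(|Y_s+\sqrt{a(t-s)}N|\ge K\big)\le2e^{-(K-1)^2/(2\bar c)}+C\varepsilon,\qquad E_0(|Y_t|\wedge\ell)^4\le C.\tag{8}$$
Itô's formula applied to $(s,y)\mapsto E\phi(y+\sqrt{a(t-s)}N)$ gives
$$\big|E_0\phi(Y_t)-E_0\phi(\sqrt{at}N)\big|\le C\varepsilon\|\phi\|_{C^2}+\frac12\int_0^tE_0\Big[|c_s-a|\,\big|\phi''(Y_s+\sqrt{a(t-s)}N)\big|\Big]ds.\tag{9}$$

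Fix a smooth even function $\chi$ with $1_{[-1,1]}\le\chi\le1_{[-1-\delta,1+\delta]}$. For $K\asymp\sqrt\ell$, put
$$f_K(y)=y^2\chi(y/K),\qquad g_K(y)=y^2-f_K(y).$$
Then $\|f_K^{(j)}\|_\infty\le CK^{2-j}$ for $j\le4$, and $g_K$ vanishes on $[-K,K]$.

**Lemma 8.** We have
$$E_0\Big[f_K(Y_1)-\int_0^1c_t\,dt\Big]=-\frac12E_0\int_0^1c_t\,g_K''(Y_t)\,dt+\mathcal J+O(\varepsilon),$$
where $0\le\mathcal J\le A\varepsilon\big((1+\delta)K\big)^{2\gamma}$.

*Proof.* Apply Itô's formula to $f_K$. The diffusion term gives the first expression on the right. Since $|f_K'(y)|\le C(|y|\wedge K)$, the drift contributes $O(\sqrt\Delta)$ by (8). Jumps larger than $\Delta^{-1/2}$ contribute $O(K^2\Delta)$.

For the other jumps the integrand is $Q(y,x)=f_K(y+x)-f_K(y)-xf_K'(y)$. It satisfies
$$|Q|\le C(x^2\wedge K|x|)\le CK^{2-r}|x|^r,\qquad|\partial_yQ|\le C\big((x^2/K)\wedge|x|\big)\le CK^{1-r}|x|^r .$$
Since $Q(0,x)=f_K(x)$ and $r\ge1$, we obtain
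$$|Q(y,x)-f_K(x)|\le C(|y|\wedge K)\,|x|^r .$$
By (8), these jumps contribute $\mathcal J+O(\varepsilon)$, where $\mathcal J=E_0\int_0^1\int f_K\,dG_t\,dt$. Finally, $0\le f_K(x)\le((1+\delta)K)^{2-r}|x|^r$, and $f_K$ vanishes beyond $\Delta^{-1/2}$. ∎

### 4.2 Theorem 1

We prove the bound on $\mathcal A_0^r$ for $\Lambda>2\gamma\bar c$. This suffices, because $\mathcal S_A^r\subset\mathcal A^r_0$ when $B=L=\bar c=A$. It also proves the upper bound in Theorem 2(a) for $H=0$.

Let $K=\sqrt{\Lambda\ell}$, and take $\delta$ with $\Lambda>(1+\delta)^2\,2\gamma\bar c$. We have
$$f_{K/(1+\delta)}(y)\le y^21_{|y|\le K}\le f_K(y).$$
For both smooth functions, the $g''$ term in Lemma 8 is $O(\varepsilon)$ by (8). Since $\varepsilon K^{2\gamma}=v^{2\gamma}$,
$$-C\varepsilon\le E_0\Big[Y_1^21_{|Y_1|\le K}-\int_0^1c_t\,dt\Big]\le(1+\delta)^{2\gamma}Av^{2\gamma}+C\varepsilon .$$
The variables in brackets have bounded second moments by (8). After their conditional means are subtracted, their average over the $n$ intervals is $O(n^{-1/2})$ in $L^2$. By (7),
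$$E|\hat V-V|\le\big((1+\delta)^{2\gamma}-\tfrac12\big)Av^{2\gamma}+O(\varepsilon).$$
Letting $\delta\downarrow0$ proves the claim about $\hat V$. Letting $\Lambda\downarrow2\gamma\bar c$ gives the minimax constant. ∎

### 4.3 Theorem 2(a) for $0<H<\gamma$

We truncate at a lower level and estimate the discarded Gaussian variance from blocks of increments. Put
$$K=(1+\delta)^3\sqrt{2\bar c(\gamma-H)\ell},\qquad\varpi=\exp\Big(-\frac{K^2}{2\bar c(1+\delta)^4}\Big)=\Delta^{(1+\delta)^2(\gamma-H)} .$$
For every fixed $j$, we have $\ell^j\varpi\Delta^H=o(\varepsilon)$. Define
$$\Gamma(a)=Eg_K(\sqrt aN)=\frac a2\int_0^1Eg_K''(\sqrt{at}N)\,dt .$$

Group the intervals into blocks of length $m=\lceil\ell^2\rceil$. In a given block, let $a$ be the initial value of $c$. Then $|c_t-a|\le L(m\Delta)^H$ throughout the block.

The functions $g_K''$ and $g_K^{(4)}$ are uniformly bounded and vanish on $[-K,K]$. So (8), together with (9) for $\phi=g_K''$, gives on each interval of the block
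$$\frac12E_0\int_0^1c_tg_K''(Y_t)\,dt=\Gamma(a)+O\big(\varepsilon+(m\Delta)^H\varpi\big)=\Gamma(a)+O(\varepsilon).\tag{10}$$

To estimate $\Gamma(a)$, let $U$ be uniform on $\{\pm m^{-1/2}\}^m$. Define the deterministic function
$$\Phi(y)=\chi\Big(\frac{|y|}{(1+\delta)\sqrt{m\bar c}}\Big)\,E\,g_K(\langle y,U\rangle),\qquad y\in\mathbb R^m .$$
On its support $|y|^2\le(1+\delta)^4m\bar c$, so Hoeffding's inequality gives $P(|\langle y,U\rangle|\ge K)\le2\varpi$. Hence $\Phi$ and its partial derivatives of order at most two are $O(m\varpi)$.

Let $\mathbf N$ be a standard Gaussian vector in $\mathbb R^m$. Then $\langle\mathbf N,U\rangle$ is standard normal. Therefore, for $a\le\bar c$,
$$|E\Phi(\sqrt a\,\mathbf N)-\Gamma(a)|\le\bar c\,E\big[|\mathbf N|^2;\ |\mathbf N|^2>(1+\delta)^2m\big]\le Cme^{-m/C}=O(\varepsilon).$$

Now evaluate $\Phi$ at the $m$ rescaled increments of the block. Using (9), replace these increments by independent $N(0,a)$ variables, one at a time from last to first. The total error is at most $Cm^2\varpi(\varepsilon+(m\Delta)^H)=O(\varepsilon)$. Hence
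$$E[\Phi(\text{block})\mid\text{past at the start of the block}]=\Gamma(a)+O(\varepsilon).\tag{11}$$

Take
$$\hat V=\frac1n\sum_{i=1}^nf_K(Y^{(i)})+\frac mn\sum_{\text{full blocks}}\Phi(\text{block})-\frac A2\varepsilon K^{2\gamma}.$$
By Lemma 8, (10) and (11), the terms $\Gamma(a)$ cancel. An incomplete last block contributes $O(m/n)=O(\varepsilon)$. The two martingale errors are $O(n^{-1/2})$ and $O(m\varpi\sqrt{m/n})$, and both are $O(\varepsilon)$. Thus
$$E|\hat V-V|\le\big((1+\delta)^{2\gamma}-\tfrac12\big)A\varepsilon K^{2\gamma}+O(\varepsilon).$$
Let $\delta\downarrow0$. ∎

### 4.4 Theorem 2(b)

We use a smooth variant of nearest-neighbour truncation [3]. Let
$$\mu(y,z)=\frac{4y^2z^2}{y^2+z^2},\qquad \mu(0,0)=0.$$
Polar coordinates give $E\mu(\sqrt aN,\sqrt aN')=a$ for independent standard normals $N,N'$. Homogeneity gives $|\partial_z^j\mu(y,z)|\le C|y|^{2-j}$ for $j\le2$. Let $\hat V$ be the average of $\mu(|Y^{(2i-1)}|\wedge\ell,\,Y^{(2i)})$ over $i\le n/2$.

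Consider one pair of intervals, and let $a$ be the initial value of $c$. On this pair $|c_t-a|\le C\Delta^H\le C\varepsilon$. The even function $\phi(y)=E\mu(y,\sqrt aN)$ satisfies $\|\phi\|_{C^2}\le C$.

By (9) on the second interval, the conditional mean of the summand is $\phi(y)+O(\varepsilon(1+y^2))$, evaluated at $y=|Y^{(2i-1)}|\wedge\ell$. By (8), this error has conditional mean $O(\varepsilon)$, and removing the clipping inside $\phi$ also costs $O(\varepsilon)$. By (9) on the first interval, the conditional mean at the start of the pair is $a+O(\varepsilon)$.

The summands have bounded second moments by (8). The average of the values $a$ is $V+O(\varepsilon)$. Hence $E|\hat V-V|=O(\varepsilon+n^{-1/2})=O(\varepsilon)$. ∎

### 4.5 Theorem 3

Here $\Delta=1/n$ and $\varepsilon=\Delta^{1-\beta/2}$, and the rescaled Lévy density is $G(x)=\theta\varepsilon|x|^{-1-\beta}$. Put
$$K=\max(K_1,K_2),\qquad K_1=\Delta^{\frac{2+2H}{4+\beta}-\frac12},\qquad K_2=\varepsilon^{-1/(4-\beta)} .$$
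Then $K$ is a positive power of $n$. Also $K\le\Delta^{-1/2}$, so $\varepsilon K^{-\beta}\le K^{-2}$. Fix an integer $q\ge2$ with $K^{2-2q}\le\Delta$.

**A truncation function that cancels the stable bias.** Cancelling the leading bias through the choice of truncation function appears in [2]. We need cancellation to a higher order. We claim that there is an even $f\in C_c^\infty(\mathbb R)$, equal to $y^2$ on $[-1,1]$, whose Fourier transform satisfies
$$\int|u|^p\hat f(u)\,du=0\quad\text{for all }p=j\beta+2l\text{ with integers }j\ge1,\ l\ge0,\ j+l<q.\tag{12}$$

If such a $p$ is an even integer, then $p\ge4$. The integral is then a multiple of $f^{(p)}(0)=0$.

For every other $p$, and every test function $\phi$ supported away from zero,
$$\int|u|^p\hat\phi(u)\,du=C_p\int\phi(x)|x|^{-1-p}dx,\qquad C_p\ne0.$$
Distinct powers are linearly independent on $(1,2)$. Any initial choice of $f$ can therefore be corrected by an even $\phi$ supported in $1<|x|<2$ so that (12) holds. This proves the claim.

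In this subsection put $f_K(y)=K^2f(y/K)$, and take $\hat V=n^{-1}\sum_if_K(Y^{(i)})$.

**Constant volatility.** Let $S^a$ be an independent Lévy process with triplet $(0,a,G)$, where $a\le\bar c$. For a constant $C_\beta>0$, Fourier inversion gives
$$Ef_K(S^a_1)=\frac{K^2}{2\pi}\int\hat f(u)\exp\Big(-\frac{au^2}{2K^2}-C_\beta\theta\varepsilon\frac{|u|^\beta}{K^\beta}\Big)du.$$
Expand the exponential through order $q-1$. By (12), every term containing $\theta$ vanishes. Among the other terms, only the one involving $f''(0)=2$ survives. Hence
$$Ef_K(S_1^a)=a+O(K^{2-2q})=a+O(\Delta).\tag{13}$$

**Stochastic volatility.** Let $a$ be the value of $c$ at the left endpoint. Apply Itô's formula to $(t,y)\mapsto Ef_K(y+S^a_{1-t})$. The jump terms cancel, and (13) gives
$$E_0f_K(Y_1)=a+O(\Delta)+E_0\int_0^1\Big[\tfrac12(c_t-a)f_K''+\sqrt\Delta\,b_tf_K'\Big](Y_t+S^a_{1-t})\,dt .$$
The process $Y$ is the sum of $M$, a stable process and a drift of size $O(\sqrt\Delta)$. For $s,t\in[0,1]$ and $z\ge1$, it follows that
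$$P_0(|Y_t+S^a_s|>z)\le C\big(e^{-z^2/C}+\varepsilon z^{-\beta}\big).$$
We also have $|f_K''-2|\le C1_{|y|>K}$, $|f_K'|\le C|y|$ and $|f_K|\le C(|y|\wedge K)^2$. Since $\beta>1$, these bounds yield
$$E_0\Big[f_K(Y_1)-\int_0^1c_t\,dt\Big]=O\big(\sqrt\Delta+\Delta^H\varepsilon K^{-\beta}\big),\qquad E_0f_K(Y_1)^2\le C(1+\varepsilon K^{4-\beta}).$$
Consequently
$$E|\hat V-V|\le C\Big(n^{-1/2}+\Delta^H\varepsilon K^{-\beta}+\sqrt{\varepsilon K^{4-\beta}/n}\Big).$$

At $K_1$, the last two terms both equal $\Delta^{(1+H)(4-\beta)/(4+\beta)}$. At $K_2$, the last term equals $n^{-1/2}$. The middle term decreases in $K$, so the choice $K=\max(K_1,K_2)$ gives the stated rate. ∎

### 4.6 Theorem 4

We return to the original units. Let $\Psi\in C_c^\infty(-1,1)$, let $\sqrt\Delta\le h\le x_0/8$, and put $k(y)=\Psi((y-x_0)/h)$. We show that
$$E_0k(Z_i)=\Delta\int k\,d\nu+O(\Delta^2/h).\tag{14}$$

Shift the sampling interval to $[0,\Delta]$, with $X_0=0$. Call a jump *large* if its absolute size exceeds $\rho=\min(1,x_0/8)$. The large jumps form a Poisson process whose intensity $\nu'=\nu1_{|x|>\rho}$ has bounded mass. Let $X'$ be $X$ with these jumps removed. For every stopping time $S\le\Delta$,
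$$|E_S(X'_\Delta-X'_S)|\le C\Delta,\qquad E_S\sup_{S\le t\le\Delta}|X'_t-X'_S|^2\le C\Delta.\tag{15}$$
Likewise $|E_0X_t'|\le C\Delta$ for $t\le\Delta$.

**Reduction to one large jump.** To reach distance $4\rho$ from zero, $X'$ must leave $[-\rho,\rho]$ and then move by at least $\rho$ again. By (15), this has probability $O(\Delta^2)$. Intervals with two or more large jumps also contribute $O(\Delta^2)$. Summing over the times $S\le\Delta$ and sizes $J_S$ of the large jumps,
$$E_0k(Z_i)=E_0\sum_Sk(X'_\Delta+J_S)+O(\Delta^2).$$

**Motion after the jump.** Put $y=X'_S+J_S$. Then
$$|E_Sk(X'_\Delta+J_S)-k(y)|\le\frac{C\Delta}{h^2+(y-x_0)^2}.$$
For $|y-x_0|\le2h$, this follows from Taylor's formula and (15). Otherwise $k(y)=0$, and it follows from Chebyshev's inequality.

Define
$$w(y)=\int k(y+x)\,\nu'(dx),\qquad e(y)=\int\frac{\nu'(dx)}{h^2+(y+x-x_0)^2}.$$
The compensation formula gives
$$E_0k(Z_i)=\int_0^\Delta E_0\big[w(X'_t)+O(\Delta)\,e(X'_t)\big]dt+O(\Delta^2).$$

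**Motion before the jump.** The density of $\nu$ is bounded on $I$. For $|y|\le x_0/4$, this gives $|w'(y)|\le C$ and $|w''(y)|+e(y)\le C/h$. For all $y$ we have $|w(y)|\le C$ and $e(y)\le C/h^2$.

It follows that $|w(y)-w(0)-yw'(0)|\le Cy^2/h$ on all of $\mathbb R$. Hence
$$E_0w(X_t')=w(0)+O(\Delta/h),\qquad E_0e(X'_t)\le C/h+C\Delta/h^2\le C/h.$$
This proves (14).

**The estimator.** Choose $\Psi$ with integral one and with vanishing moments of orders $1,\dots,\lfloor\alpha\rfloor$. Set
$$\hat\nu=\frac1{Th}\sum_{i=1}^nk(Z_i).$$
By (14), the conditional bias is $O(h^\alpha+\Delta/h^2)$. Applying (14) to $\Psi^2$ gives $E_0k(Z_i)^2\le C\Delta h$. Therefore
$$E|\hat\nu-\nu(x_0)|\le C\big(h^\alpha+\Delta h^{-2}+(Th)^{-1/2}\big).$$
The choice $h=\frac{x_0}8\max\big(T^{-1/(2\alpha+1)},\Delta^{1/(\alpha+2)}\big)$ completes the proof. ∎
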